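\documentclass[reqno,12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb,amsfonts}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{question}{Question}

\newcommand{\eps}{\varepsilon}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pk}{\mathfrak{a}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capa}{Cap}

\title[The limit aggregate of long-range DLA]{One-dimensional long-range diffusion-limited aggregation: \\ the limit aggregate for all tail exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

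\begin{abstract}
We determine the size of the limit aggregate $A_\infty$ of one-dimensional diffusion-limited aggregation with step distribution of order $|x|^{-1-\alpha}$. Almost surely $|A_\infty\cap[-n,n]|=n^{d+o(1)}$, where $d=1-\alpha$ for $0<\alpha\le\frac12$, $d=\frac12$ for $\frac12\le\alpha\le2$, and $d=\frac{\alpha-1}2$ for $2\le\alpha<3$. The exponent was known only for $\alpha>2$, by work of Amir. For $\frac12<\alpha<3$ we find the order of magnitude up to constants. We also prove the conjecture of Amir, Angel, Benjamini and Kozma that for $\alpha<1$ the $n$-particle aggregate has diameter $n^{\max(2,1/\alpha)+o(1)}$.
\end{abstract}

\maketitle

\section{Introduction}

Long-range diffusion-limited aggregation (DLA) on $\Z$ was introduced by Amir, Angel, Benjamini and Kozma \cite{AABK}. Particles arrive from infinity one at a time, each following a symmetric random walk with step $\xi$. When a particle tries to jump onto an occupied site, it stays where it is and its own site becomes occupied. This produces sets $\{0\}=A_0\subset A_1\subset\cdots$ with $|A_n|=n+1$. The known growth rates of $D_n=\diam A_n$ are as follows.

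\begin{thm}[\cite{AABK,AAK}]\label{T:old}
Suppose $\P(|\xi|=k)\sim ck^{-1-\alpha}$. Then a.s.\ $D_n=n^{\beta+o(1)}$, with $\beta=1$ for $\alpha>3$, $\beta=\frac2{\alpha-1}$ for $2<\alpha\le3$, $\beta=2$ for $1<\alpha<2$, and $\beta=\frac1\alpha$ for $\alpha<\frac13$. For $\frac13<\alpha<1$, a.s.
\[
n^{\max(2,1/\alpha)+o(1)}\le D_n\le n^{\frac{2}{\alpha(2-\alpha)}+o(1)}.
\]
\end{thm}

Both papers conjecture that the last lower bound is sharp. Our subject is the limit aggregate $A_\infty=\bigcup_nA_n$ and its counting function $N(n)=|A_\infty\cap[-n,n]|$. If late particles rarely reach the old part of the aggregate, one should have
\begin{equation}\label{e:guess}
N(n)=n^{1/\beta+o(1)}.
\end{equation}
Amir \cite{A} proved that $A_\infty$ has positive density when $\alpha>3$, and that \eqref{e:guess} holds for $2<\alpha<3$ under the tail condition
\begin{equation}\label{e:T}
c_1n^{-\alpha}\le\P(\xi\ge n)\le c_2n^{-\alpha}\qquad\text{for all }n\ge1.\tag{T}
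\end{equation}
(At $\alpha=3$, \eqref{e:guess} is immediate from Theorem \ref{T:old}.) For $0<\alpha<2$, both \cite{AABK} and \cite{A} leave open whether \eqref{e:guess} holds, and even whether $A_\infty$ can be all of $\Z$.

We answer these questions and prove the conjecture. All walks are symmetric and aperiodic. We assume only \eqref{e:T}, except in one lower bound, which uses
\begin{equation}\label{e:P}
c_1|x|^{-1-\alpha}\le\P(\xi=x)\le c_2|x|^{-1-\alpha}\qquad\text{for all large }|x|.\tag{P}
\end{equation}
This is still weaker than the hypothesis of Theorem \ref{T:old}.

\begin{thm}\label{T:exponent}
Assume \eqref{e:T} with $0<\alpha<3$, and if $\alpha<\frac12$ assume also \eqref{e:P}. Then a.s.
\[
|A_\infty\cap[-n,n]|=n^{d(\alpha)+o(1)},\qquad
d(\alpha)=\begin{cases}1-\alpha&0<\alpha\le\frac12,\\ \frac12&\frac12\le\alpha\le2,\\ \frac{\alpha-1}2&2\le\alpha<3.\end{cases}
\]
For $\alpha<\frac12$, condition \eqref{e:T} alone gives $\limsup\log N(n)/\log n=1-\alpha$ a.s.
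\end{thm}

For $\frac12<\alpha<3$ the error in the exponent can be removed. Set
\begin{equation}\label{e:m}
m(r)=\begin{cases}\sqrt r&\frac12<\alpha<2,\\ \sqrt{r\log(er)}&\alpha=2,\\ r^{(\alpha-1)/2}&2<\alpha<3.\end{cases}
\end{equation}

\begin{thm}\label{T:sharp}
Assume \eqref{e:T} with $\frac12<\alpha<3$. There are $c,C>0$ such that for all $n,\lambda\ge1$,
\[
\P\big(N(n)\ge\lambda m(n)\big)\le Ce^{-c\lambda},\qquad\P\big(N(n)\le m(n)/\lambda\big)\le C/\lambda.
\]
In particular $\E N(n)$ is of order $m(n)$, and for each $\eps>0$, a.s.\ for all large $n$,
\[
m(n)(\log n)^{-1-\eps}\le N(n)\le Cm(n)\log\log n.
\]
\end{thm}

\begin{thm}\label{T:diam}
Assume \eqref{e:T}. If $0<\alpha\le2$ then a.s.\ $D_n=n^{\max(2,1/\alpha)+o(1)}$. If $\frac12<\alpha<3$ then $m(D_n)/n$ and $n/m(D_n)$ are tight. Thus in probability $D_n$ has order $n^2$ for $\frac12<\alpha<2$, order $n^2/\log n$ for $\alpha=2$, and order $n^{2/(\alpha-1)}$ for $2<\alpha<3$.
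\end{thm}

So $A_\infty$ has zero density for every $0<\alpha<3$. The prediction \eqref{e:guess} is true for $\alpha\ge\frac12$ and false for $\alpha<\frac12$, where the exponent is $1-\alpha$ rather than $\alpha$.

For the upper bounds we do not estimate the harmonic measure of any single aggregate. We study the expected total number of visits $W(x)$ that all the particles pay to $x$, an analogue of the odometer in internal aggregation (see e.g.\ \cite{LP}). The generator of the walk maps $W$ to the accumulated harmonic measure $\nu$, so a bound on $\nu$ makes $W$ regular. Since $W$ stops growing at occupied sites, it then grows little near them. Once an interval of length $r$ holds $m(r)$ particles, these send offspring to distances of order $r$, which freezes $W$ around the interval and improves the bound on $\nu$. We close this loop by a blow-up argument of the kind used in elliptic regularity. The resulting bound on $W$ also controls long jumps, and hence the diameter.

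When $\alpha<\frac12$, a set with exponent below $1-\alpha$ is too thin to shield any of its neighbours from the walk. This gives the lower bound along a subsequence. To get it at every scale, we prove a law of large numbers for the time at which a scale begins to be shielded. That part adapts methods from long-range percolation: the growth estimates of Biskup \cite{B}, Trapman \cite{Tr} and Chatterjee and Dey \cite{CD}, and the subadditivity, variance and convexity arguments of Biskup and Lin \cite{BL}. DLA lacks the monotonicity and independence of those models. We compensate by taking the worst case over initial sets, and by using the observation of \cite{AAK} that a remote family of particles evolves like a time-changed DLA.

\section{Preliminaries and notation}

From now on \eqref{e:T} holds with $0<\alpha<3$. Write $p(x)=\P(\xi=x)$, $p(x,A)=\sum_{a\in A}p(x-a)$ and $I(x,r)=[x-r,x+r]\cap\Z$. For a function $f$ let
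\[
\nabla f(x)=f(x+1)-f(x),\quad\Delta_yf(x)=f(x+y)+f(x-y)-2f(x),\quad Lf=\tfrac12\sum_yp(y)\Delta_yf.
\]
Let $X_t$ be the walk run in continuous time at rate $1$, let $P_t(x)=\P(X_t-X_0=x)$, and let $\psi(\theta)=\E[1-\cos\theta\xi]$. Positive constants $c,C$ depend on the walk and may change from line to line. We write $a\approx b$ for $cb\le a\le Cb$.

The time the walk needs to travel a distance $r$ is measured by $\phi(r)=1/\E[1\wedge(\xi/r)^2]$. For $r\ge1$ it has order $r^\alpha$, $r^2/\log(er)$ or $r^2$, according as $\alpha<2$, $\alpha=2$ or $\alpha>2$.

For $\alpha\le\frac12$ we fix an arbitrary $\gamma\in(0,\alpha)$, on which constants may depend, and extend \eqref{e:m} by $m(r)=r^{1-\alpha+\gamma}$. We put $\gamma=\alpha-\frac12$ for $\frac12<\alpha\le2$, and $\gamma=\frac{\alpha+1}2$ for $2<\alpha<3$. In all cases $0<\gamma<\alpha\wedge2$, and the function
\[
\omega(r)=m(r)\phi(r)/r
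\]
satisfies, for $1\le r\le r'$,
\begin{equation}\label{e:omega}
c(r'/r)^{\gamma/2}\le\frac{\omega(r')}{\omega(r)}\le C(r'/r)^\gamma,\qquad m(r)\omega(r)\ge cr^\alpha.
\end{equation}
For $\alpha>\frac12$ we have $m(r)\omega(r)\approx r^\alpha$.

\begin{lemma}\label{L:grad}
For $\ell\ge1$, $\|\nabla P_{\phi(\ell)}\|_1\le C/\ell$.
\end{lemma}

\begin{proof}
By \eqref{e:T}, $\P(cr<|\xi|\le r)\ge\P(|\xi|>r)$ for a small $c$ and all large $r$. Hence $\E[\xi^2;|\xi|\le r]\ge cr^2/\phi(r)$ for large $r$. Together with aperiodicity this gives $\psi(\theta)\ge c/\phi(1/|\theta|)$ for $0<|\theta|\le\pi$.

Let $t=\phi(\ell)$, and let $Q$ be the law of the sum of the jumps of size at most $\ell$ made by time $t$. As $P_t$ is the convolution of $Q$ with a probability measure, it suffices to bound $h=\nabla Q$. We have $\hat Q=e^{-t\psi_\ell}$, where $\psi_\ell(\theta)=\E[1-\cos\theta\xi;|\xi|\le\ell]$, and
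\[
t\psi_\ell(\theta)\ge t\psi(\theta)-2\ge c|\ell\theta|^{\alpha\wedge1}-C,\qquad|t\psi_\ell'(\theta)|\le\ell^2|\theta|.
\]
Therefore $\|\hat h\|_2^2\le C\ell^{-3}$ and $\|\hat h'\|_2^2\le C\ell^{-1}$. By Cauchy--Schwarz and Parseval,
\[
\|h\|_1^2\le\sum_x\frac1{\ell^2+x^2}\sum_x(\ell^2+x^2)h(x)^2\le C\ell^{-2}.\qedhere
\]
\end{proof}

When $\alpha<1$, the lemma and Markov's inequality give, for all $t,r>0$,
\begin{equation}\label{e:heat}
\|P_t\|_\infty\le\|\nabla P_t\|_1\le Ct^{-1/\alpha},\qquad\P\Big(\sup_{s\le t}|X_s-X_0|\ge r\Big)\le t\,\E\Big[1\wedge\frac{|\xi|}r\Big]\le Ctr^{-\alpha}.
\end{equation}

\subsection{DLA from an arbitrary initial set}

Let $A\subset\Z$ be finite and non-empty. For a recurrent walk, let $G_A(y,x)$ be the expected number of visits to $x$ before entering $A$, starting from $y$, and set
\[
g_A(x)=\lim_{y\to\infty}\tfrac12\big(G_A(y,x)+G_A(-y,x)\big).
\]
For a transient walk, let $u_A(x)$ be the probability that the walk from $x$ never visits $A$, so that $u_A=0$ on $A$. Let $e_A(a)=\sum_xp(x-a)u_A(x)$ for $a\in A$, let $\capa A=\sum_{a\in A}e_A(a)$, and set $g_A=u_A/\capa A$. In both cases $g_A\ge0$, and $g_A=0$ on $A$.

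\begin{defn}
The \textbf{DLA started from} a finite set $B\neq\emptyset$ has $A_0=B$. Given the past, with probability $p(x-a)g_{A_k}(x)$ the next particle is added at $x$ and is declared a \textbf{child} of $a\in A_k$. We write $\P_B$ for the law of this process, and $\P=\P_{\{0\}}$.
\end{defn}

These are the gluing formulas of \cite[Lemma 2.1]{AABK} and \cite[Section 2]{AAK}. We express them through the potential kernel
\[
\pk(x)=\int_0^\infty\big(P_t(0)-P_t(x)\big)\,dt=\frac1{2\pi}\int_{-\pi}^\pi\frac{1-\cos x\theta}{\psi(\theta)}\,d\theta.
\]
The second formula shows that $L\pk=\delta_0$, that $|\Delta_y\pk|\le2\pk(y)$, and (by the Riemann--Lebesgue lemma) that $\Delta_y\pk(x)\to0$ as $|x|\to\infty$.

\begin{lemma}\label{L:g}
There is a probability measure $H_A$ on $A$ such that $g_A-\pk*H_A$ is constant. Consequently $Lg_A=H_A$, and $H_A(a)$ is the probability that the next particle is a child of $a$.
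\end{lemma}

\begin{proof}
In the transient case, decomposing at the last visit to $A$ gives $1-u_A=G*e_A$, where $G=\int_0^\infty P_t\,dt=G(0)-\pk$. Take $H_A=e_A/\capa A$.

In the recurrent case we may assume $0\in A$. By \cite[\S\S29--30]{S76}, $G_{\{0\}}(y,x)=\pk(y)+\pk(x)-\pk(y-x)$, and the hitting distribution $H_A(y,\cdot)$ of $A$ from $y$ has limits as $y\to\pm\infty$. By the strong Markov property,
\[
G_A(y,x)=\pk(y)-\pk(y-x)+\sum_{a\in A}H_A(y,a)\big(\pk(x-a)-\pk(a)\big).
\]
On averaging over $\pm y$, the first two terms become $-\frac12\Delta_x\pk(y)$, which tends to $0$.
\end{proof}

\section{The structure of the limit aggregate}

\subsection{An upper bound for walks with $0<\alpha<3$}

For stopping times $\sigma\le\tau\le n$ define
\[
W^B_{\sigma,\tau}=\E_B\sum_{\sigma\le k<\tau}g_{A_k},\qquad\nu^B_{\sigma,\tau}=\E_B\sum_{\sigma\le k<\tau}H_{A_k}.
\]
These are finite, since $g_A(a+y)\le\Delta_yg_A(a)\le2\pk(y)$ for $a\in A$. Any such pair $W,\nu$ satisfies
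\begin{equation}\label{e:W}
W\ge0,\qquad W=0\text{ on }B,\qquad LW=\nu,\qquad\Delta_yW=-\int_0^\infty\Delta_yP_t*\nu\,dt.
\end{equation}
Let
\[
M_n=\sup\Big\{\frac{\nu^B_{0,n}(I(x,r))}{m(r)}:\ B\text{ finite and non-empty},\ x\in\Z,\ r\ge1\Big\}.
\]
This sequence is non-decreasing, and $M_n\le n$. All our upper bounds come from the next proposition.

\begin{prop}\label{P:main}
$\sup_nM_n<\infty$.
\end{prop}

We first show how $M_n$ controls the regularity of $W$.

\begin{lemma}\label{L:reg}
Let $W=W^B_{\sigma,\tau}$ with $\tau\le n$, and let $y\ne0$ and $\ell\ge1$.
\begin{enumerate}
\item For all $x$, $|\Delta_yW(x)|\le CM_n\omega(|y|)$. Hence $W(x+y)\le2W(x)+CM_n\omega(|y|)$.
\item If $a\in B$ then $W(a+y)\le CM_n\omega(|y|)$. Among the first $n$ particles, the expected number of children of $a$ at distance at least $\ell$ from $a$ is at most $CM_n\ell^{-\alpha}\omega(\ell)$.
\end{enumerate}
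\end{lemma}

By the strong Markov property, part (2) also applies to a point added at a stopping time, from that time on.

\begin{proof}
Let $\nu=LW$ and $t_j=\phi(2^j)$. Cut $\Z$ into blocks $J$ of $2^j$ consecutive integers. We have $\max_JP_{t_j}\le2^{-j}\sum_JP_{t_j}+\sum_J|\nabla P_{t_j}|$, so $\sum_J\max_JP_{t_j}\le C2^{-j}$ by Lemma \ref{L:grad}. Since $\nu(J)\le M_nm(2^j)$,
\[
\|P_{t_j}*\nu\|_\infty\le CM_n2^{-j}m(2^j).
\]
For $t\ge3t_j$ write $P_t=P_{t-3t_j}*P_{t_j}*P_{t_j}*P_{t_j}$. The operator $\Delta_y$ is a product of two first differences, which we place on two of the factors $P_{t_j}$. This gives
\[
\|\Delta_yP_t*\nu\|_\infty\le C\min(1,y^24^{-j})\,M_n2^{-j}m(2^j).
\]
Use this on $[3t_j,3t_{j+1}]$, noting that $t_{j+1}\le4t_j$, and use $\|\nu\|_\infty\le M_n$ on $[0,3t_0]$. By \eqref{e:W}, \eqref{e:omega} and $0<\gamma<2$,
\[
|\Delta_yW|\le CM_n\sum_{j\ge0}\min(1,y^24^{-j})\,\omega(2^j)\le CM_n\omega(|y|).
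\]
The rest of (1) follows from $W(x-y)\ge0$. For (2) take $x=a$. The expected number of children in question is $\sum_{|y|\ge\ell}p(y)W^B_{0,n}(a+y)$, which we sum over dyadic ranges using \eqref{e:T} and $\gamma<\alpha$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:main}]
Suppose that $M_n\to\infty$. By translation invariance there are $B_n$ and $r_n$ with
\begin{equation}\label{e:near}
\nu^{B_n}_{0,n}(I(0,r_n))\ge\tfrac12M_nm(r_n).
\end{equation}
An empty interval carries no harmonic measure. So, by the strong Markov property, we may choose $B_n$ to meet $I(0,r_n)$. A point has at most $2\ell$ children within distance $\ell$, so Lemma \ref{L:reg}(2) gives $\nu_{0,n}^{B_n}(x)\le2\ell+CM_n\ell^{\gamma-\alpha}$ for all $x$ and $\ell\ge1$. Thus $\|\nu^{B_n}_{0,n}\|_\infty=o(M_n)$, which forces $r_n\to\infty$. We now write $M,B,r$ for $M_n,B_n,r_n$.

\medskip
\emph{Step 1: passing to a limit.} Let $\kappa_n$ be the probability measure giving mass $\phi(r)p(z)(1\wedge(z/r)^2)$ to $z/r$, for $z\in\Z$. For $t>0$,
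\begin{equation}\label{e:kappa}
\kappa_n(|h|>t)\le C\phi(r)r^{-\alpha}t^{-\alpha}\le Ct^{-\alpha}.
\end{equation}
Along a subsequence, $\kappa_n$ converges weakly to some $\kappa$, and $r^\alpha\P(\xi/r\in\cdot)$ converges vaguely on $\R\setminus\{0\}$. Let $Z\subset\R\setminus\{0\}$ be the support of the latter limit. It is symmetric, and by \eqref{e:T} it meets $[t,Ct]$ for every $t>0$. If $\alpha\ge2$ then $\phi(r)=o(r^\alpha)$, so $\kappa=\delta_0$. If $\alpha<2$ then $\phi(r)\approx r^\alpha$, so $Z$ lies in the support of $\kappa$. Define
\[
\LL\varphi=\int\partial_h\varphi\,\kappa(dh),\qquad\text{where}\quad\partial_h\varphi=\frac{\Delta_h\varphi}{2(1\wedge h^2)},\quad\partial_0\varphi=\tfrac12\varphi''.
\]

Let $W=W^B_{\sigma,\tau}$ for any choice of stopping times $\sigma\le\tau\le n$, and let $\nu=LW$. Consider the rescaled function $\tilde W(y)=W(ry)/(M\omega(r))$ on $r^{-1}\Z$. It vanishes somewhere in $[-1,1]$, so $0\le\tilde W(y)\le C(1+|y|)^\gamma$ by Lemma \ref{L:reg}. For $|h|\le1$ and every integer $j\ge1$,
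\[
|\tilde W(y+h)-\tilde W(y)|\le\tfrac1j|\tilde W(y+jh)-\tilde W(y)|+j\|\Delta_h\tilde W\|_\infty,
\]
and $\|\Delta_h\tilde W\|_\infty\le C|h|^{\gamma/2}$. So the linear interpolations of the functions $\tilde W$ are locally equicontinuous. Along a further subsequence they converge locally uniformly to a continuous $w$ with $0\le w(y)\le C(1+|y|)^\gamma$. For $\varphi\in C_c^\infty(\R)$, the symmetry of $L$ gives
\begin{equation}\label{e:limit}
\frac1{Mm(r)}\sum_x\varphi(x/r)\nu(x)=\int\Big(\frac1r\sum_{y\in r^{-1}\Z}\tilde W(y)\,\partial_h\varphi(y)\Big)\kappa_n(dh)\longrightarrow\int w\,\LL\varphi.
\end{equation}
Indeed, the Riemann sums converge locally uniformly in $h$ and are $O((1+|h|)^\gamma)$, and this bound is uniformly integrable by \eqref{e:kappa}.

Let $f$ be the limit obtained from $W^B_{0,n}$. It has a zero in $[-1,1]$. By \eqref{e:near},
\begin{equation}\label{e:nontrivial}
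\int f\,\LL\varphi\ge\tfrac12\qquad\text{whenever }\varphi\in C_c^\infty(\R),\ \varphi\ge\mathbf 1_{[-1,1]}.
\end{equation}

\medskip
\emph{Step 2: splitting the limit.} We claim that for every $x\in\R$ and $0<\delta<\frac14$ we can write $f=f_1+f_2$, where $f_1,f_2$ are limits as in Step 1, and
\begin{enumerate}
\item[(a)] $\int f_1\LL\varphi=0$ for all smooth $\varphi$ supported in $(x-\delta/2,x+\delta/2)$;
\item[(b)] $f_2(x+z)\le C\delta^{\gamma/2}$ for all $z\in Z$, with $C$ independent of $x,z,\delta$.
\end{enumerate}
Let $J=I(xr,\delta r)$, and let $\tau$ be the first $k$ with $|A_k\cap J|\ge m(r)$, or $n$ if that is smaller. Let $f_1$ and $f_2$ be subsequential limits obtained from $W^B_{0,\tau}$ and $W^B_{\tau,n}$.

The quantity $\nu^B_{0,\tau}(I(xr,\delta r/2))$ is the expected number of particles up to time $\tau$ whose parent lies in $I(xr,\delta r/2)$. At most $m(r)+1$ of these land in $J$. Each of the others is at distance at least $\delta r/2$ from its parent, and that parent is one of the first $\lceil m(r)\rceil$ occupied points of $J$. By Lemma \ref{L:reg}(2),
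\[
\nu^B_{0,\tau}(I(xr,\delta r/2))\le(m(r)+1)\big(1+CM(\delta r)^{\gamma-\alpha}\big)=o(Mm(r)).
\]
Now (a) follows from \eqref{e:limit}.

For (b), fix $z\in Z$ and let $J'=I((x+z)r,2\delta r)$. Consider the DLA started from any $B'$ with $|B'\cap J|\ge m(r)$. Let $\tau'$ be the first time the aggregate meets $J'$, or $n$ if that is smaller. At most one particle is added to $J'$ by time $\tau'$, so
\[
\sum_{a\in B'\cap J}\ \sum_{y\in J'}p(y-a)\,W^{B'}_{0,\tau'}(y)\le1.
\]
Since $z\in Z$, for large $n$ and all $a\in J$ we have $\sum_{y\in J'}p(y-a)\ge\P(|\xi/r-z|<\delta)\ge c_{z,\delta}r^{-\alpha}$. Hence, by \eqref{e:omega}, some $y\in J'$ has
\[
W^{B'}_{0,\tau'}(y)\le\frac{r^\alpha}{c_{z,\delta}\,m(r)}\le C_{z,\delta}\,\omega(r).
\]
Also $W^{B'}_{\tau',n}(y)\le CM\omega(4\delta r)$, by Lemma \ref{L:reg}(2) applied at time $\tau'$. Lemma \ref{L:reg}(1) extends the bound from $y$ to the whole interval:
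\[
W^{B'}_{0,n}\le2C_{z,\delta}\,\omega(r)+CM\omega(4\delta r)\qquad\text{on }J'.
\]
By the strong Markov property at $\tau$, the same bound holds for $W^B_{\tau,n}$. Divide by $M\omega(r)$ and use $M\to\infty$ to get (b).

\medskip
\emph{Step 3: the contradiction.} Suppose first that $\alpha\ge2$, so that $\LL\varphi=\frac12\varphi''$. By \eqref{e:limit}, $f_2$ is convex. By (b) it is bounded on a set which is unbounded in both directions, so it is constant. By (a), $f$ is then affine near $x$. Since $x$ was arbitrary, $f$ is affine, contradicting \eqref{e:nontrivial}.

Now let $\alpha<2$, and let $x$ be a zero of $f$. Then $f_1(x)=0$. We show by a maximum principle that $f_1$ vanishes on $x+Z$. Let $f_1^s$ be the mollification of $f_1$ at scale $s$. By (a), $\LL f_1^s=0$ on $(x-\delta/4,x+\delta/4)$ for small $s$. Fix $\eps>0$, and let $\chi(y)=1-e^{-(y-x)^2}$ and $F_s=f_1^s+\eps\chi$. Since $F_s\ge\eps\chi$ and $F_s(x)\to0$ as $s\to0$, the function $F_s$ has a global minimum at a point $y_s\to x$. There $\partial_hF_s(y_s)\ge0$ for all $h$, so by Fatou's lemma
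\[
\int_{h\ne0}\frac{f_1(x+h)+f_1(x-h)}{2(1\wedge h^2)}\,\kappa(dh)\le\liminf_{s\to0}\LL F_s(y_s)\le\eps\|\LL\chi\|_\infty.
\]
As $\eps$ is arbitrary and $f_1$ is continuous, $f_1=0$ on $x+Z$.

By (b), $f\le C\delta^{\gamma/2}$ on $x+Z$ for every $\delta$, so $f=0$ on $x+Z$. The zero set of $f$ is thus closed, non-empty and invariant under translation by elements of $Z$. Since $Z$ is symmetric and has arbitrarily small elements, $f\equiv0$. This again contradicts \eqref{e:nontrivial}.
\end{proof}

By monotone convergence, Lemma \ref{L:reg}(2) now holds for $n=\infty$, with a constant in place of $M_n$.

\begin{coro}\label{C:upper}
For all $r,\lambda\ge1$, $\P(N(r)\ge\lambda m(r))\le Ce^{-c\lambda}$.
\end{coro}

\begin{proof}
Let $Y$ be the number of particles ever added to $I(0,r)$. Suppose first that $B$ meets $I(0,r)$. Separate these particles according to whether their parent lies in $I(0,2r)$. This gives
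\[
\E_BY\le\nu^B_{0,\infty}(I(0,2r))+\P(|\xi|>r)\sum_{|x|\le r}W^B_{0,\infty}(x)\le Cm(r)+Cr^{1-\alpha}\omega(r)\le Cm(r).
\]
For general $B$ we wait for the first particle in $I(0,r)$, which adds $1$ to the bound. So there is an integer $q\le Cm(r)$ with $\P_B(Y\ge q)\le\frac12$ for every $B$. By the strong Markov property, $\P_B(Y\ge jq)\le2^{-j}$.
\end{proof}

\subsection{Walks with $\frac12\le\alpha<3$, and the diameter}

Joining each particle to its parent turns $A_n$ into a tree, and $D_n$ is at most the sum of the lengths $|e|$ of its edges. By Lemma \ref{L:reg}(2), the expected number of edges of length at least $\ell$ is at most $Cn\ell^{-\alpha}\omega(\ell)$. Hence for integers $r\ge1$,
\begin{equation}\label{e:D}
\P(D_n\ge r)\le\frac1r\,\E\sum_e(|e|\wedge r)\le\frac{Cn}r\sum_{\ell=1}^r\ell^{-\alpha}\omega(\ell)\le\begin{cases}Cn/m(r)&\alpha>\frac12,\\ Cnr^{\gamma-\alpha}&\alpha\le\frac12.\end{cases}
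\end{equation}

\begin{proof}[Proof of Theorem \ref{T:sharp}]
The first estimate is Corollary \ref{C:upper}. If $N(n)\le k$ then $D_k>n$, so the second is \eqref{e:D} for $k=\lfloor m(n)/\lambda\rfloor$ particles. The almost sure bounds follow by the Borel--Cantelli lemma along $n=2^j$ and monotonicity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:diam}]
For $\alpha>\frac12$ we have $\P(D_n\le r)\le\P(N(r)>n)\le Ce^{-cn/m(r)}$. With \eqref{e:D} this gives tightness, and the Borel--Cantelli lemma gives the almost sure exponent. For $\alpha\le\frac12$, \eqref{e:D} gives $D_n\le n^{1/\alpha+o(1)}$ a.s., because $\gamma$ is arbitrary.

The lower bound for $\alpha\le\frac12$ is the argument of \cite{AAK}, which we check under \eqref{e:T}. Let $\diam A\le r$, $a\in A$ and $|z|\ge\Lambda r$, with $\Lambda\ge4$. By \eqref{e:heat}, the expected time that $X$ spends in $I(a,2r)$ is at least $cr^\alpha$ if it starts in $A$. If it starts at $a+z$, this time is at most
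\[
C\int_0^\infty\min\big(t(\Lambda r)^{-\alpha},rt^{-1/\alpha}\big)\,dt=Cr^\alpha\int_0^\infty\min\big(t\Lambda^{-\alpha},t^{-1/\alpha}\big)\,dt.
\]
So $u_A(a+z)\ge\frac12$ when $\Lambda$ is a large constant. As $\capa A\le|A|$, the next edge is longer than $r$ with probability at least $\frac12\P(|\xi|\ge\Lambda r)\ge cr^{-\alpha}$. Thus $\P(D_n\le r)\le\exp(-cnr^{-\alpha})$, and $D_n\ge n^{1/\alpha-o(1)}$ a.s.
\end{proof}

Corollary \ref{C:upper}, with $\gamma$ arbitrary when $\alpha\le\frac12$, gives all the upper bounds in Theorem \ref{T:exponent}. The lower bound follows from Theorem \ref{T:sharp} for $\alpha>\frac12$, and from Theorem \ref{T:diam} for $\alpha=\frac12$. Only the lower bounds for $\alpha<\frac12$ remain.

\subsection{Walks with $0<\alpha<\frac12$}

These walks are transient. We run the DLA in continuous time: $x$ is added to $A(t)$ as a child of $a\in A(t)$ at rate $p(x-a)u_{A(t)}(x)$. Each point has children at rate $e_{A(t)}(a)\le1$, so there is no explosion, and the jump chain is $(A_n)$. The following claim explains the exponent $1-\alpha$.

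\begin{claim}\label{C:limsup}
Under \eqref{e:T}, $\limsup\log N(n)/\log n\ge1-\alpha$ a.s.
\end{claim}

\begin{proof}
Let $A\ni0$ satisfy $|A\cap I(0,r)|\le r^{1-\alpha-\eps}$ for large $r$, and let $X_0=0$. Take $r=t^{(1+\eps)/\alpha}$. A visit to $A$ lasts a unit of time with probability at least $1/e$. So by \eqref{e:heat}, for large $t$, the probability that $X$ visits $A$ during $[t,2t]$ is at most
\[
Ctr^{-\alpha}+Ct^{1-1/\alpha}r^{1-\alpha-\eps}\le Ct^{-\eps}.
\]
Summing over $t=2^j$, we see that $X$ has a last visit to $A$. Hence $p(x-a)u_A(x)>0$ for some $a\in A$ and $x\notin A$. If this held for $A=A_\infty$, the rate of adding $x$ would have an infinite integral over time. But for each $x$ that integral has expectation at most $1$.
\end{proof}

For the rest of this subsection assume \eqref{e:P}. We need two standard bounds (compare \cite[Sections 2 and 3]{AAK}):
\begin{equation}\label{e:pot}
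1-u_A(x)\le C\sum_{a\in A}(1\vee|x-a|)^{\alpha-1},\qquad\sum_{a\in A\cap I(0,r)}e_A(a)\le Cr^{1-\alpha}\quad(r\ge1).
\end{equation}
For the first, split the compound Poisson identity $xP_t(x)=t\sum_zzp(z)P_t(x-z)$ at $|z|=t^{1/\alpha}$. By \eqref{e:heat} and \eqref{e:P} this gives $P_t(x)\le C/|x|$. Together with $P_t\le Ct^{-1/\alpha}$ we get $G(x)\le C(1\vee|x|)^{\alpha-1}$, and $1-u_A=G*e_A$. The second sum is at most $\capa(A\cap I(0,r))\le\capa I(0,r)\le\sum_{|a|\le r}\P(|a+\xi|>r)$.

Set $b=2(1-\alpha)\in(1,2)$ and $\vartheta=\log_2b\in(0,1)$. For a level $\mu>0$ let
\[
\rho(\mu)=\exp(\mu+\mu^{3/4}),\qquad\eta(\mu)=\exp(-\sqrt\mu).
\]
The powers $\mu^{3/4}$ and $\sqrt\mu$ only serve to absorb errors.

\begin{defn}
The \textbf{potential} of $A$ at $x$ on scale $r$ is $V_A(x,r)=\sum_{a\in A}(r\vee|x-a|)^{\alpha-1}$. The \textbf{shielding time} of $x$ at level $\mu$ is
\[
\sigma(x,\mu)=\inf\{t\ge0:V_{A(t)}(x,\rho(\mu))\ge\eta(\mu)\},\qquad\sigma(\mu)=\sigma(0,\mu).
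\]
\end{defn}

Points outside $I(0,r')$ contribute equally to $V_A(0,r)$ and $V_A(0,r')$ when $r\le r'$. So, whenever $\eta(\mu')\le\eta(\mu)/2$,
\begin{equation}\label{e:mass}
\sigma(\mu)<\sigma(\mu')\quad\Longrightarrow\quad\big|A(\sigma(\mu))\cap I(0,\rho(\mu'))\big|\ge\tfrac12\eta(\mu)\rho(\mu)^{1-\alpha}.
\end{equation}
We therefore want to show that nearby levels are shielded in their natural order.

\begin{prop}\label{P:LLN}
There is a deterministic function $\Phi(\lambda)\approx\lambda^{1/\vartheta}$ such that for each $\lambda>0$, $\P$-a.s.\ $2^{-k}\sigma(\lambda b^k)\to\Phi(\lambda)$. Moreover $2\Phi(\lambda)\le\Phi(\lambda_1)+\Phi(\lambda_2)$ whenever $\lambda_1+\lambda_2=2\lambda$ and $\lambda_1,\lambda_2\le\sqrt b\,\lambda$.
\end{prop}

The proof needs three lemmas. The first limits the growth of a single family. For $0\in B$, let $U(t)$ consist of $0$ and its descendants at time $t$. All suprema over $B$ below are over finite sets containing $0$.

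\begin{lemma}\label{L:growth}
For $t\ge1$ and $x\in\Z$,
\[
q_t(x):=\sup_B\P_B(x\in U(t))\le\exp(Ct^\vartheta)(1+|x|)^{-1-\alpha/2}.
\]
\end{lemma}

\begin{proof}
Let $\Gamma(t)=\sup_B\E_B|U(t)|$. Generation $j$ has expected size at most $t^j/j!$. Hence $\Gamma(t)\le e^t$, and for $k\ge e^2t$ the generations beyond $k$ have total expected size at most $e^{-k}$.

Take $k=\lceil e^2t\rceil$ and $r\ge1$. By \eqref{e:pot}, points of $I(0,r)$ have at most $Ctr^{1-\alpha}$ children by time $t$, in expectation. Any other descendant of generation at most $k$ has an edge longer than $r/k$ in its line of descent. Apply the strong Markov property when that edge is created. We get
\[
\Gamma(t)\le2+Ctr^{1-\alpha}+C(k/r)^\alpha\int_0^t\Gamma(s)\Gamma(t-s)\,ds.
\]
Choose $r=\sup_{s\le t}\Gamma(s)\Gamma(t-s)$. Then $h=\log\Gamma$ satisfies
\begin{equation}\label{e:h}
h(t)\le(1-\alpha)\sup_{s\le t}\big(h(s)+h(t-s)\big)+2\log t+C\qquad(t\ge1).
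\end{equation}

We compare $h$ with $\chi(t)=t^\vartheta-t^{\vartheta/2}+1$. Writing $j_\beta(y)=(1-\alpha)(y^\beta+(1-y)^\beta)$ for $y\in[0,1]$,
\[
\chi(t)-(1-\alpha)\big(\chi(yt)+\chi(t-yt)\big)=(1-j_\vartheta(y))t^\vartheta+(j_{\vartheta/2}(y)-1)t^{\vartheta/2}+1-b.
\]
Here $j_\vartheta\le1$, with equality only at $y=\frac12$, where $j_{\vartheta/2}>1$. So the right side is at least $ct^{\vartheta/2}$ for all $y$, once $t\ge t_0$. Let $Q=\sup_{[0,T]}h/\chi$. If $Q$ exceeds a large constant, then \eqref{e:h} gives $h\le Q\chi-1$ on $[t_0,T]$, so that $Q=\sup_{[0,t_0]}h/\chi\le2t_0$. Thus $Q$ is bounded uniformly in $T$, and $\Gamma(t)\le\exp(Ct^\vartheta)$ for $t\ge1$.

Now let $x\ne0$ and $k=\lceil e^2t+3\log(1+|x|)\rceil$. The same decomposition at a long edge gives
\[
q_t(x)\le e^{-k}+t\,\Gamma(t)\sup_y\sum_{|z|\ge|x|/k}p(z)\,q_t(y-z).
\]
For $s\in[0,1]$, H\"older's inequality bounds the sum by $C(k/|x|)^{\alpha+s}\|q_t\|_{1/s}$. Since $q_t(0)=1$, we get for all $x$
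\[
q_t(x)\le Ct^3\,\Gamma(t)\,\|q_t\|_{1/s}\,(1+|x|)^{-s-2\alpha/3}.
\]
In particular $\|q_t\|_{1/s'}\le Ct^3\Gamma(t)\|q_t\|_{1/s}$ for $s'=1\wedge(s+\alpha/2)$. Starting from $\|q_t\|_\infty=1$, a bounded number of steps gives $\|q_t\|_1\le\exp(Ct^\vartheta)$. The last display with $s=1$ completes the proof.
\end{proof}

Call $B\ni0$ \textbf{$\ell$-isolated} if all its other points are at distance at least $\ell$ from $0$. Define
\[
F(\mu)=\sup_B\E_B\sigma(\mu),\qquad F_\ell(\mu)=\sup_{B\ \ell\text{-isolated}}\E_B\sigma(\mu),\qquad S(\mu)=\sup_B\E_B[\sigma(\mu)^2].
\]

\begin{lemma}\label{L:sub}
The following hold for all large $\mu$.
\begin{enumerate}
\item $F(\mu)\approx\mu^{1/\vartheta}$ and $S(\mu)\le C\mu^{2/\vartheta}$.
\item If $\mu=(1-\alpha)(\mu_1+\mu_2)$ with $\mu_1,\mu_2\le\mu/\sqrt b$, and $\ell=\rho(\mu)^{\alpha/2}$, then for all $B\ni0$,
\[
\E_B\sigma(\mu)\le\E_B\sigma(\mu_1)+F_\ell(\mu_2)+2.
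\]
\item $S(b\mu)\le2S(\mu)+2F(\mu)^2+C\mu^{1/\vartheta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $r=\rho(\mu)$, $\eta=\eta(\mu)$ and $\sigma=\sigma(\mu)$. Call $x\in I(0,r)$ \emph{free} for $A$ if $u_A(x)\ge\frac12$ and $\dist(x,A)\ge r^{\alpha/2}$. Before time $\sigma$, the average of $1-u_A$ over $I(0,r)$ is at most $CV_A(0,r)\le C\eta$ by \eqref{e:pot}, and $|A\cap I(0,2r)|\le(2r)^{1-\alpha}$. So at least $r$ sites are free. By \eqref{e:P}, each free site is added at rate at least
\begin{equation}\label{e:rate}
c\,|A\cap I(0,r)|\,r^{-1-\alpha}.
\end{equation}
In particular, before $\sigma$ points are added to $I(0,r)$ at rate at least $cr^{-\alpha}$, and fewer than $r^{1-\alpha}$ can be added. This gives the crude bound $S(\mu)\le C\rho(\mu)^2$.

Let $\mu_1,\mu_2$ be as in (2), and note that $\mu_i\ge\alpha\mu$. Write $\rho_i=\rho(\mu_i)$, $\eta_i=\eta(\mu_i)$ and $\sigma_1=\sigma(\mu_1)$. Since $\mu_i^{3/4}\ge b^{1/8}\mu^{-1/4}\mu_i$,
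\begin{equation}\label{e:slack}
(\rho_1\rho_2)^{1-\alpha}\ge r\exp(c\mu^{3/4}),\qquad\eta/\eta_i\le\exp(-c\sqrt\mu).
\end{equation}
Let $K=\lceil(r/\rho_2)^{1-\alpha}\rceil$, and cut $\Z$ into blocks of $s=\lfloor r/(2K)\rfloor$ consecutive integers. A particle added during $(\sigma_1,\sigma]$ is a \emph{seed} if its site was free just before, and its block contains no earlier seed. We keep only the first $K$ seeds, and denote their positions by $x_i$ and their arrival times by $t_i$.

Let $T$ be the time from $\sigma_1$ until either $\sigma$ or the arrival of the $K$th seed, with $T=0$ if $\sigma\le\sigma_1$. During this period at least $r/2$ free sites lie in blocks without a seed. By \eqref{e:mass} and \eqref{e:rate}, seeds arrive at rate at least $c\eta_1\rho_1^{1-\alpha}r^{-\alpha}$. So by \eqref{e:slack},
\[
(\E_BT^2)^{1/2}\le\frac{CKr^\alpha}{\eta_1\rho_1^{1-\alpha}}\le\frac{Cr}{\eta_1(\rho_1\rho_2)^{1-\alpha}}\le1.
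\]

Let $Y_i=(\sigma(x_i,\mu_2)-t_i)_+$ if the $i$th seed exists, and $Y_i=0$ otherwise. Let $Y=\frac1K\sum_iY_i$. The set $A(t_i)-x_i$ is $\ell$-isolated. By the strong Markov property at $t_i$, the conditional mean of $Y$ given the history up to $\sigma_1$ is at most $F_\ell(\mu_2)$, and $\E_BY^2\le S(\mu_2)$.

Suppose all $K$ seeds exist. They lie in distinct blocks, so for every $a$,
\[
\sum_i(\rho_2\vee|x_i-a|)^{\alpha-1}\le3\rho_2^{\alpha-1}+2\sum_{j=1}^K(js)^{\alpha-1}\le CKr^{\alpha-1}.
\]
For $|a|>2r$ the left side is also at most $CK|a|^{\alpha-1}$. Hence $\sum_iV_A(x_i,\rho_2)\le CKV_A(0,r)$ for every $A$. It follows that at most $CK\eta/\eta_2$ seeds have $\sigma(x_i,\mu_2)<\sigma$. All the others have $Y_i\ge\sigma-t_K$. Whether or not all $K$ seeds exist, we conclude that
\begin{equation}\label{e:pathwise}
\sigma\le\sigma_1+T+(1+\eps_\mu)Y,\qquad\eps_\mu=C\exp(-c\sqrt\mu).
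\end{equation}

Take $\mu_1=\mu_2=\mu/b$ in \eqref{e:pathwise} and compute $L^2$ norms:
\begin{equation}\label{e:S}
\sqrt{S(\mu)}\le1+(1+\eps_\mu)\sqrt{2S(\mu/b)+2F(\mu/b)^2}\le1+2(1+\eps_\mu)\sqrt{S(\mu/b)}.
\end{equation}
Iterating from the crude bound gives $F(\mu)\le\sqrt{S(\mu)}\le C\mu^{1/\vartheta}$. Now (3) follows from \eqref{e:S}, and (2) follows by taking expectations in \eqref{e:pathwise}.

Finally, $\sigma\le t$ forces $|A(t)|\ge\eta r^{1-\alpha}\ge e^{\mu/2}$. For $B=\{0\}$ and $t=c\mu^{1/\vartheta}$ this has probability at most $\frac12$, by Lemma \ref{L:growth}. So $F(\mu)\ge c\mu^{1/\vartheta}$.
\end{proof}

The last lemma says that an isolated point is shielded essentially no later than the origin of the standard DLA.

\begin{lemma}\label{L:iso}
There is a constant $\Lambda$ such that for large $\mu$ and every $e^{\Lambda\mu}$-isolated $B$,
\[
\E_B[\sigma(\mu)\wedge2F(\mu)]\le\E\sigma(\mu)+1.
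\]
\end{lemma}

\begin{proof}
We first show that if $U\subset I(0,\ell)$, $U'\cap I(0,\ell')=\emptyset$ and $\sqrt{\ell'}\ge2\ell\ge2$, then
\begin{equation}\label{e:factor}
\sum_yp(y,U)\,\big|u_{U\cup U'}(y)-u_{U'}(0)u_U(y)\big|\le C\ell^2\eps,\qquad\eps=(\ell')^{-\alpha/4}.
\end{equation}
The terms with $|y|>\sqrt{\ell'}$ contribute at most $C\ell\eps^2$. Let $|y|\le\sqrt{\ell'}$ and $s=(\ell')^{3\alpha/4}$. By \eqref{e:heat}, the walk from $y$ meets $U'$ by time $s$ with probability at most $C\eps$. So $|u_{U'}(y)-P_s*u_{U'}(y)|\le C\eps$. Also $|y|\,\|\nabla P_s\|_1\le C\eps$, and hence $|u_{U'}(y)-u_{U'}(0)|\le C\eps$. If $T,T'$ are the entrance times to $U,U'$, it follows that
\begin{align*}
u_{U\cup U'}(y)&=u_{U'}(y)-\E\big[u_{U'}(X_T);T<T'\mid X_0=y\big]\\
&=u_{U'}(0)\big(u_U(y)+\P(T'<T<\infty\mid X_0=y)\big)+O(\eps).
\end{align*}
The last probability is at most $C\ell(\ell')^{\alpha-1}\le C\ell\eps$ by \eqref{e:pot}. Summing over $y$ gives \eqref{e:factor}.

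Let $U'(t)=A(t)\setminus U(t)$, and let $\zeta$ be the first time that $U(t)\not\subset I(0,\ell)$ or $U'(t)$ meets $I(0,\ell')$. Put $t_*=2F(\mu)\le C\mu^{1/\vartheta}$. Apply Lemma \ref{L:growth} to the family of each point of $B$. If $e^{\Lambda\mu}\ge2\ell'$, we get
\[
\P_B(\zeta\le t_*)\le e^{C\mu}\big(\ell^{-\alpha/2}+\ell'e^{-\alpha\Lambda\mu/2}\big).
\]
Take $\ell=e^{\Lambda_1\mu}$ and $\ell'=e^{\Lambda_2\mu}$, and choose the constants $\Lambda_1,\Lambda_2,\Lambda$ large, in this order. Then $\ell'\ge\rho(\mu)$, and both $\P_B(\zeta\le t_*)$ and the right side of \eqref{e:factor} are at most $e^{-\mu}$.

For finite $U\ni0$ let $h(U)=\E_U\sigma(\mu)$, so that $0\le h\le F(\mu)$. If $V_U(0,\rho(\mu))<\eta(\mu)$, conditioning on the first step gives
\[
\sum_yp(y,U)u_U(y)\big(h(U\cup\{y\})-h(U)\big)=-1.
\]
Before $\sigma(\mu)\wedge\zeta$ this applies to $U(t)$. At such times \eqref{e:pot} also gives $1-u_{U'(t)}(0)\le CV_{A(t)}(0,\rho(\mu))\le C\eta(\mu)$. Under $\P_B$, the site $y$ joins $U(t)$ at rate $p(y,U(t))u_{A(t)}(y)$. So by \eqref{e:factor}, $h(U(t))$ has drift at most $-1+\eps'$ before $\sigma(\mu)\wedge\zeta$, where $\eps'=C\eta(\mu)+e^{-\mu}F(\mu)$. Optional stopping gives $(1-\eps')\,\E_B[\sigma(\mu)\wedge\zeta\wedge t_*]\le h(\{0\})$. Therefore
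\[
\E_B[\sigma(\mu)\wedge t_*]\le h(\{0\})+t_*(\eps'+e^{-\mu})\le\E\sigma(\mu)+1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:LLN}]
Fix $\lambda$, and consider only large $k$. Write $\mu_k=\lambda b^k$, $\hat\sigma_k=2^{-k}\sigma(\mu_k)$ and $f_k=2^{-k}F(\mu_k)$. By Lemma \ref{L:sub}(2),
\begin{equation}\label{e:double}
F(\mu_{k+1})+2\le2\big(F(\mu_k)+2\big).
\end{equation}
So $f_k$ converges to a limit $\Phi(\lambda)$, and $\Phi(\lambda)\approx\lambda^{1/\vartheta}$ by Lemma \ref{L:sub}(1). Applying Lemma \ref{L:sub}(2) to the levels $\lambda_1b^k$ and $\lambda_2b^k$, with $\mu=\lambda b^{k+1}$, gives the inequality $2\Phi(\lambda)\le\Phi(\lambda_1)+\Phi(\lambda_2)$. It remains to show that $\sum_k\E(\hat\sigma_k-f_k)^2<\infty$.

Let $v_k=4^{-k}S(\mu_k)-f_k^2\ge0$. By Lemma \ref{L:sub}(3), $v_{k+1}\le\frac12v_k+f_k^2-f_{k+1}^2+O(2^{-k})$. Summing over $k$ shows that $\sum_kv_k<\infty$. For $B\ni0$ let $d_k(B)=f_k-\E_B\hat\sigma_k\ge0$. Expanding the square,
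\begin{equation}\label{e:var}
\E_B(\hat\sigma_k-f_k)^2\le v_k+2f_kd_k(B).
\end{equation}
So we need $\sum_kd_k(\{0\})<\infty$: the initial set $\{0\}$ must be almost as slow as the slowest one.

Let $d_k^*$ be the infimum of $d_k(B)$ over $e^{\Lambda\mu_k}$-isolated sets $B$. Fix $j$ with $\frac\alpha2b^{j+1}\ge\Lambda$, and let $\ell=\rho(\mu_{k+j+1})^{\alpha/2}\ge e^{\Lambda\mu_k}$. Apply Lemma \ref{L:sub}(2) once to all $B$, and then $j$ times to $\ell$-isolated $B$. With \eqref{e:double} this gives
\begin{align*}
F(\mu_{k+j+1})&\le F(\mu_{k+j})+F_\ell(\mu_{k+j})+2\le F_\ell(\mu_k)+\sum_{i=k}^{k+j}\big(F(\mu_i)+2\big)\\
&\le2^{j+1}\big(F(\mu_k)+2\big)-2^kd_k^*.
\end{align*}
Thus $d_k^*\le2^{j+1}(f_k-f_{k+j+1})+2^{j+2-k}$. The sum telescopes, so $\sum_kd_k^*<\infty$.

Finally we use Lemma \ref{L:iso}, the inequality $(y-2f)_+\le(y-f)^2/(4f)$, and \eqref{e:var}. For $e^{\Lambda\mu_k}$-isolated $B$ they give
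\[
\E\hat\sigma_k+2^{-k}\ge\E_B[\hat\sigma_k\wedge2f_k]\ge f_k-\tfrac32d_k(B)-\frac{v_k}{4f_k}.
\]
Hence $d_k(\{0\})\le\frac32d_k^*+v_k/(4f_k)+2^{-k}$, which is summable because $f_k\to\Phi(\lambda)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:exponent}]
In view of Section 3.2 and Claim \ref{C:limsup}, we only need to show that $\liminf\log N(n)/\log n\ge1-\alpha$ when $\alpha<\frac12$ and \eqref{e:P} holds.

By Proposition \ref{P:LLN} there is an $i_0$, depending only on $b$, such that for every $q$ the sequence $(\Phi(i/q))_{i\ge i_0}$ is convex. For a large integer $q$ we have $\Phi(i_0/q)<\Phi(1)$, so this sequence is strictly increasing for $i\ge q$. Hence a.s., for all large $k$ and all $q\le i\le3q$, the levels $\mu=ib^k/q$ and $\mu'=(i+1)b^k/q$ satisfy $\sigma(\mu)<\sigma(\mu')$. By \eqref{e:mass},
\[
N(\rho(\mu'))\ge\tfrac12\eta(\mu)\rho(\mu)^{1-\alpha}\ge e^{(1-\alpha)\mu}.
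\]
For every large $n$ one such pair has $\rho(\mu')\le n$ and $\mu\ge(1-3/q)\log n$. So $N(n)\ge n^{(1-\alpha)(1-3/q)}$ for all large $n$, and $q$ can be taken arbitrarily large.
\end{proof}

\section{The aggregation tree and open questions}

The edges from particles to their parents form the aggregation tree of \cite{A}, where finiteness of the degrees is studied for walks with $\alpha>2$. Proposition \ref{P:main} gives a uniform bound, which also covers walks of infinite variance.

\begin{coro}
Assume \eqref{e:T} with $0<\alpha<3$. For every $k$, the probability that the $k$th particle has degree at least $\lambda$ in the aggregation tree is at most $Ce^{-c\lambda}$. In particular, a.s.\ all degrees are finite.
\end{coro}

\begin{proof}
By Proposition \ref{P:main} with $r=1$, the expected number of future children of a given point is bounded uniformly in the current aggregate. Now iterate Markov's inequality as in Corollary \ref{C:upper}.
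\end{proof}

The exponent of $A_\infty$ is now known for every $\alpha>0$ under \eqref{e:P}. Our arguments leave two finer points open.

\begin{question}
What is the exact order of $N(n)$ for $\alpha\le\frac12$ and for $\alpha=3$?
\end{question}

\begin{question}
For $\alpha<\frac12$, does $\log N(n)/\log n$ converge under \eqref{e:T} alone?
\end{question}

\end{document}
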